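\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.15in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\cl}{\mathscr C}
\newcommand{\one}{\mathbf 1}
\newcommand{\A}{\mathsf A}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Capa}{Cap}

\begin{document}

\title{The critical window for percolation on finite transitive graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider bond percolation on an arbitrary connected transitive graph with $V$
vertices. Let $\cl_1$ be the largest cluster, fix a vertex $o$, and set
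\[
R(p)=\frac{(\E_p|\cl_1|)^3}
{V^2\big(1+\sum_{y\ne o}\P_p(o\leftrightarrow y,\ o\notin\cl_1)^{3/2}\big)}.
\]
We show that the equation $R(p)=1$ locates the phase transition, up to powers of
$\log V$ in the value of $R$. If $R$ is small at some parameter, then at all smaller
parameters there are many clusters comparable to the largest. If $R$ is large at some
parameter, then at all larger parameters there is a unique giant cluster, of size
$(1+o(1))\sqrt{V\chi}$, where $\chi$ is the susceptibility. This giant may have vanishing
density. We assume nothing about degree, dimension or expansion, and no triangle
condition. The result answers, up to logarithmic factors, the part of a question of
Nachmias and Peres that concerns the relative sizes of clusters. The proof compares the
quadratic variation of exploration martingales with the two-point function.
\end{abstract}

\maketitle

\noindent{\small\emph{MSC 2020.} 60K35, 05C80, 82B43.\\
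\emph{Keywords and phrases.} Percolation, transitive graph, critical window, giant
component, exploration martingale.}

\section{Introduction and main result}

\subsection{Percolation on finite transitive graphs}
Let $G$ be a finite, simple, connected, vertex-transitive graph with $V\ge3$ vertices,
and fix a vertex $o$. Under $\P_p$ the edges are open independently with probability
$p$. We write $\cl(x)$ for the cluster of $x$, and $\cl_1,\cl_2,\dots$ for the clusters
in decreasing order of size, with ties broken uniformly at random. Put
\[
\tau_p(x,y)=\P_p(x\leftrightarrow y),\qquad
\chi_p=\E_p|\cl(o)|,\qquad M_p=\E_p|\cl_1|.
\]
Discarding the largest cluster gives the truncated quantities
\[
\tau^*_p(x,y)=\P_p(x\leftrightarrow y,\ x\notin\cl_1),\qquad
\chi^*_p=\sum_y\tau^*_p(o,y)=\frac1V\,\E_p\sum_{i\ge2}|\cl_i|^2 .
\]

\subsection{Giant component}
On the complete graph, percolation passes through three phases \cite{ER,Bol}. First
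there are many clusters of about the largest size. Then, in the critical window, a few
clusters of size $V^{2/3}$ compete. Finally one of them takes over. It does so while
its density is still vanishing, and no rival appears afterwards.

For general transitive graphs, the theory concerns clusters of size proportional to
$V$. Easo and Hutchcroft \cite{EH} proved that such a cluster is unique in the strictly
supercritical regime, apart from an explicit class of dense graphs, and Easo \cite{Easo}
determined when it has a sharp threshold. These results do not describe the birth of the
giant. On infinite transitive graphs, uniqueness of the infinite cluster persists when
$p$ is increased, by theorems of H\"aggstr\"om and Peres \cite{HP} and Schonmann
\cite{Sch}. We know of no earlier counterpart for giants of vanishing density on general
finite transitive graphs.

\subsection{Critical window}
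Borgs, Chayes, van der Hofstad, Slade and Spencer \cite{BCHSS} defined the critical
point by
\begin{equation}\label{e:BCHSS}
\chi_{p_c}=\lambda V^{1/3},
\end{equation}
with $\lambda$ a small constant, and justified this under the triangle condition. For
the hypercube and the Hamming graphs, the supercritical phase is described in \cite{HN}
and the scaling limit in the window in \cite{BBN}. Federico, van der Hofstad, den
Hollander and Hulshof \cite{FHHH} expanded the solution of \eqref{e:BCHSS} on Hamming
graphs.

As is stressed in \cite[Section 1.6]{FHHH}, the exponent $1/3$ ties \eqref{e:BCHSS} to
the mean-field universality class. In low dimensions, the birth of the giant was
analysed in \cite{BCKS} under scaling postulates, verified there for $d=2$. Nachmias and
Peres \cite[Section 7]{NP} asked for a definition that works on every finite transitive
graph. They expected a window in which the two largest clusters are comparable and
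the largest is not concentrated. The candidate they proposed, the maximiser of
$\chi_p'/\chi_p$, was tested on the complete graph by Janson and Warnke \cite{JW}.

One obstacle is that the relevant properties are not monotone events. It is not evident
that a unique giant cannot later acquire a rival, or that there is only one window.

\subsection{A critical point for every transitive graph}
Define
\begin{equation}\label{e:R}
H^*_p=1+\sum_{y\ne o}\tau_p^*(o,y)^{3/2},\qquad
R(p)=\frac{M_p^3}{V^2H_p^*}.
\end{equation}
The function $R$ is continuous, takes values in $[V^{-3},V]$, and has $R(0)=V^{-2}$ and
$R(1)=V$. We propose the equation $R(p_c)=1$ as a replacement for \eqref{e:BCHSS}.

\begin{thm}[The phase transition on a finite transitive graph]\label{t:main}
There is an absolute constant $C\ge2$ such that the following holds, with
$L=C(\log V)^C$, for every $G$ and all $0\le p\le q\le1$.
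\begin{enumerate}
\item[(a)] \emph{(Irreversibility.)}
$R(q)\ge L^{-1}\min\{R(p)^{4/3},R(p)^{1/36}\}$.
\item[(b)] \emph{(Subcritical phase.)} With $\P_p$-probability at least
$1-LR(q)^{1/2}$, there are at least $L^{-1}R(q)^{-1/2}$ clusters of size at least
$|\cl_1|/L$.
\item[(c)] \emph{(Supercritical phase.)}
\[
\E_q\sum_{i\ge2}|\cl_i|^2+\Var_q|\cl_1|\le L\,R(p)^{-1/36}M_q^2 .
\]
Moreover, in the standard monotone coupling, the largest cluster at $q$ contains the
largest cluster at $p$ with probability at least $1-LR(p)^{-1/36}$.
\end{enumerate}
\end{thm}

In (b) and (c), the value of $R$ at one parameter controls the model at all parameters
on one side of it. No gap between $p$ and $q$ is needed. The next statement follows
directly; for its middle part see \eqref{e:NR}.

\begin{cor}[The critical window]\label{c:window}
Take any sequence of connected transitive graphs with $V\to\infty$, and let
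\[
p_-=\max\{p:R(p)\le L^{-4}\},\qquad p_+=\min\{p:R(p)\ge L^{72}\}.
\]
Then $p_-<p_+$, and the following hold uniformly in $p$.
\begin{itemize}
\item For $p\le p_-$, with high probability at least $L$ clusters have size at least
$|\cl_1|/L$.
\item For $p_-\le p\le p_+$, the quantities $M_p$, $\sqrt{V\chi_p}$ and
$V^{2/3}(H_p^*)^{1/3}$ agree up to factors $L^{O(1)}$.
\item For $p\ge p_+$, we have $|\cl_1|/\sqrt{V\chi_p}\to1$ and $|\cl_2|/|\cl_1|\to0$ in
probability.
\end{itemize}
\end{cor}

This applies, for instance, to tori of every dimension and shape. It is also consistent
with \eqref{e:BCHSS}. Under the triangle condition, $M_{p_c}$ has order $V^{2/3}$ at the
solution of \eqref{e:BCHSS} by \cite{BCHSS}, and Proposition~\ref{p:size} below then
gives $R(p_c)=L^{O(1)}$.

\subsection{What is not proved}
Because of the logarithmic losses, we do not obtain non-concentration of $|\cl_1|$
inside the window, so that part of the question of Nachmias and Peres remains open. The
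two largest clusters are shown to be comparable up to and including $p_-$, but not
throughout $[p_-,p_+]$. In particular, we do not know whether
$\E_p|\cl_2|\le M_p/L^{O(1)}$ forces $R(p)$ to be large. A simple sufficient condition
comes from the bound $R(p)\ge M_p^3/(V^2(1+\E_p|\cl_2|))$. Finally, we do not estimate
$p_+-p_-$. No general bound of the form $o(p_+)$ is possible: on $K_n\times K_2$, two
giants coexist with positive probability at $p=c/n$ for every $c>1$.

\subsection{Outline}
In Section~\ref{s:mart} we explore clusters in continuous time on an arbitrary graph.
We show that the covariations of the resulting martingales reproduce the two-point
function, and deduce a domination principle. In Section~\ref{s:sub} we bound the
capacity of a cluster by its volume and prove Theorem~\ref{t:main}(b). In
Section~\ref{s:super} we show that large clusters at $q$ must contain the giant at $p$,
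and complete the proof of (a) and (c).

Several ideas have earlier sources. For the Gaussian free field on metric graphs there
is an exact relation between exploration martingales and capacity \cite{DW,DPR}, and
Section~\ref{s:mart} gives an approximate version for Bernoulli percolation. Its main
input is Gladkov's three-point inequality \cite{Gla}. Revealing bits in continuous time
is in the spirit of \cite{EG}. Corollary~\ref{c:GZ} is a form, with logarithmic loss, of
a conjecture of Gladkov and Zimin \cite[Conjecture 6.3]{GZ}. The plan of testing a
cluster at a higher parameter against the giant at a lower one is related to the
sandcastle argument of \cite{EH}. Recent non-perturbative results for infinite graphs,
such as \cite{OAI,QM}, are not used.

\section{Exploration martingales on arbitrary graphs}\label{s:mart}

Transitivity plays no role in this section. We collect known tools in
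Section~\ref{ss:tools} and define the exploration in Section~\ref{ss:expl}. The
estimates are proved in Sections~\ref{ss:dec}--\ref{ss:dom}.

\subsection{Conventions and tools}\label{ss:tools}
A \emph{network} is a graph with at most $n\ge3$ vertices and at most $n^2$ edges, in
which each edge $e$ is open independently with probability $p_e$. Later we take
$n=V+2$. We write $f\lesssim g$ if $f\le C(\log n)^Cg$ for an absolute constant $C$, and
$f\approx g$ if $f\lesssim g\lesssim f$. The symbol $\eta$ stands for an error $n^{-k}$,
where $k$ can be made as large as we wish by enlarging these constants. It may change
from line to line. An estimate holds \emph{with overwhelming probability} (w.o.p.) if it
fails with probability at most $\eta$. Such estimates survive union bounds over
polynomially many events.

Brackets denote probabilities of connection patterns. Vertices in the same group are
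connected, and groups separated by a bar lie in different clusters. For example,
$[xy|a]=\P(x\leftrightarrow y\not\leftrightarrow a)$. Measures on vertices are
nonnegative, $|\mu|$ is the total mass, and $T\mu(x)=\sum_y\tau(x,y)\mu(y)$. Functions
and kernels are extended linearly to measures. We write $\tau_D$ and $T_D$ when only
paths avoiding the vertex set $D$ are allowed.

Besides the Harris and BK inequalities \cite{Gri}, we use three results valid on every
network.

\smallskip\noindent\emph{The BHK inequalities} \cite{BHK}. Given
$a\not\leftrightarrow g$, increasing functions of $\cl(a)$ are positively correlated
with each other, and negatively correlated with increasing functions of $\cl(g)$.

\smallskip\noindent\emph{Gladkov's inequality} \cite[Theorem 1.1]{Gla}. For all
$x,y,z$,
\begin{equation}\label{e:gla}
[xyz]^2\le8\,[xy]\,[xz]\,[yz].
\end{equation}

\noindent\emph{Hutchcroft's universal tightness} \cite[Section 2]{Hut}. With
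$M=\E|\cl_1|$, an absolute constant $C$, and all $t>0$,
\begin{equation}\label{e:tight}
\P(|\cl_1|\ge tM)\le Ce^{-t/C},\qquad \P(|\cl_1|\le tM)\le Ct .
\end{equation}
In particular, $|\cl_1|\lesssim M$ w.o.p. (The bounds are stated in \cite{Hut} for a
quantile of $|\cl_1|$, and they imply that this quantile is comparable to $M$.)

\smallskip
We also need three standard facts about martingales. Here $\E_t$ denotes conditional
expectation at time $t$.
\begin{enumerate}
\item[(M1)] If $Z$ is a continuous martingale with $|Z|\le n^2$, then w.o.p.
\[
\sup_t|Z_t-Z_0|^2\lesssim\langle Z\rangle_\infty+\eta,\qquad
\langle Z\rangle_\infty\lesssim\sup_t|Z_t-Z_0|^2+\eta .
\]
\item[(M2)] Let $Z$ be continuous, adapted and increasing, and let $\zeta$ be a stopping
time. If $\E_\sigma[Z_\infty-Z_\sigma]\le c$ on $\{\sigma<\zeta\}$ for every stopping
time $\sigma$, then $Z_\zeta-Z_0\lesssim c$ w.o.p.
\item[(M3)] If $0\le F\le n^2$, $c\ge1$ and $F\lesssim c$ w.o.p., then
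$\sup_t\E_tF\lesssim c$ w.o.p.
\end{enumerate}
For (M1), write $Z-Z_0$ as a time change of a Brownian motion $W$. The probability that
$\sup_{s\le t}W_s^2\notin[t/\lambda,\lambda t]$ is at most $Ce^{-\lambda/C}$, and we take
a union bound over $O(\log n)$ dyadic times $t$. For (M2), iterating Markov's inequality
gives $\P(Z_\zeta-Z_0>2jc)\le2^{-j}$. Finally, (M3) is Doob's inequality applied to the
contribution of the exceptional event.

\subsection{The continuous exploration}\label{ss:expl}

\begin{defi}[Exploration from a vertex $a$]\label{d:expl}
The state consists of the current edge probabilities and an \emph{absorbed set} $\A$,
initially $\{a\}$. A \emph{boundary edge} is an edge of positive probability with
exactly one endpoint in $\A$. At each step we choose a boundary edge $e$, with outer
endpoint $z$, and perform one of two operations. Both choices may depend on the past.
\begin{itemize}
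\item \textbf{Reveal.} Let $p_e$ move as a Brownian motion until it hits $\{0,1\}$. If
it hits $1$, add $z$ to $\A$.
\item \textbf{Delete.} Set $p_e=0$ instantaneously.
\end{itemize}
The exploration is \emph{complete} if it continues until no boundary edge is left.
\end{defi}

A revealed edge ends up open with its original probability. Without deletions, the
current product measure is therefore the conditional law of the configuration, and a
complete exploration ends with $\A=\cl(a)$. The expected duration is at most $n^2$.

During an exploration, brackets refer to the current probabilities, while $\tau$ always
refers to the original ones. A superscript $0$ means that $p_e$ is set to $0$, and
$\partial=\partial/\partial p_e$. Any probability $F$ is affine in $p_e$, so
$\mathrm dF=\partial F\dd W$ while $e$ is revealed, where $W$ is the driving Brownian
motion. A star on a process denotes its supremum over time.

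\subsection{A decoupling inequality}\label{ss:dec}

\begin{lem}\label{l:dec}
Let $a\ne g$. Let $\mathcal C$ be the cluster of $a$ in the network without $g$, and put
$X_\infty=\P(a\leftrightarrow g\mid\mathcal C)$. For all vertices $x,y$ and measures
$\nu$,
\begin{gather}
0\le[xa|g]\,[yg]-[xa|yg]\lesssim[xya|g]+\eta,\label{e:dec1}\\
\sum_y\nu(y)\big([ayg]-[ag][yg]\big)\lesssim
\Big(\E[X_\infty^2]\sum_{x,y}\nu(x)\nu(y)[xya|g]\Big)^{1/2}+\eta|\nu|.\label{e:dec2}
\end{gather}
\end{lem}

\begin{proof}
We may assume that $[a|g]>0$, that $x,y\ne g$, and that $\nu$ is a probability measure
not charging $g$. For \eqref{e:dec1} take $\nu=\delta_y$. Explore from $a$, revealing all
boundary edges except those leading to $g$. Set
\[
X=[ag],\qquad Q=1-X,\qquad \phi=\sum_y\nu(y)[yg],\qquad
\rho=Q^{-1}\sum_y\nu(y)[ya|g].
\]
Then $X$ and $\phi$ are martingales under $\P$, and $\rho$ is a martingale under
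$\mathrm d\tilde\P=(Q_\infty/Q_0)\dd\P$. We claim that, while $Q>0$,
\begin{equation}\label{e:dphi}
0\le\partial\phi\le X\,\partial\rho+\rho\,\partial X .
\end{equation}
By linearity it suffices to take $\nu=\delta_y$. Then $\partial X=[zg|a]^0$ and
\[
\partial\phi=[zy|ag]^0+[ay|zg]^0,\qquad
Q\,\partial\rho=[zy|a|g]^0-[ay|zg]^0+\rho\,\partial X .
\]
By BHK, $[ay|zg]^0\le\rho^0\partial X$, so $\partial\rho\ge0$ at $p_e=0$. The derivative
of a ratio of affine functions has constant sign, so $\rho\ge\rho^0$. Hence
$[ay|zg]^0\le\rho\,\partial X$ and $[zy|a|g]^0\le Q\,\partial\rho$. Given a cluster
$\cl(z)$ that avoids $a$ and $g$, the probability of $a\leftrightarrow g$ is at most
$X$. Thus $[zy|ag]^0\le(X/Q)[zy|a|g]^0$, and \eqref{e:dphi} follows.

Now let
\[
\Delta=\sum_y\nu(y)\big(\tau(y,g)-\tau_{\mathcal C}(y,g)\big)
=\phi_0-\phi_\infty+X_\infty\rho_\infty\in[0,1].
\]
By \eqref{e:dphi},
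$\langle\phi\rangle_\infty\le2(X^*)^2\langle\rho\rangle_\infty
+2(\rho^*)^2\langle X\rangle_\infty$. Apply (M1) to $\phi$ and $X$ under $\P$, and to
$\rho$ under $\tilde\P$. We obtain
\[
\Delta\lesssim X^*\rho^*+\eta
\]
outside an event whose measure under $Q_\infty\dd\P$ is at most $\eta$.

Conditioning on $\mathcal C$ shows that the left side of \eqref{e:dec2} equals
$\E[Q_\infty\Delta]$. Since $\rho_\infty=\nu(\mathcal C)$, the Cauchy--Schwarz inequality
and Doob's $L^2$ inequality give \eqref{e:dec2}.

Likewise, the middle expression in \eqref{e:dec1} equals
$\E[Q_\infty\Delta;x\in\mathcal C]$. At the first time that $\rho\ge\ell$, BHK gives
$[xya|g]\ge\ell\,[xa|g]$. By optional stopping,
$\E[Q_\infty;x\in\mathcal C,\rho^*\ge\ell]$ is at most $1/\ell$ times the initial value
of $[xya|g]$. Integrating over $\ell\in[\eta,1]$ proves \eqref{e:dec1}.
\end{proof}

\begin{cor}\label{c:GZ}
The covariance $c=[xzg]-[xg][zg]\ge0$ satisfies
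\[
c\lesssim[xz|g]+\eta\qquad\text{and}\qquad
c^2\lesssim[xg]\,[zg]\,\big([xz|g]+\eta\big).
\]
\end{cor}

\begin{proof}
The first bound is \eqref{e:dec1} with $(a,x,y)$ replaced by $(z,z,x)$. It implies the
second when $c\le[xg][zg]$. Otherwise $[xz]\le[xz|g]+2c$, and \eqref{e:gla} gives
$c^2\le8[xg][zg]([xz|g]+2c)$. Now use the first bound again.
\end{proof}

\subsection{Quadratic variation and the two-point function}
For an exploration from $a$, define
\begin{gather*}
u(x)=[xa],\qquad v(x)=\partial u(x)=[zx|a]^0,\qquad
\Lambda_t(x,y)=\int_0^tv(x)v(y)\dd s,\\
K(x,y)=[xy|a],\qquad S(x,y)=[xy]-u(x)u(y).
\end{gather*}
We write $\Lambda=\Lambda_\infty$. This matrix is positive semidefinite. Note that $S-K$
is the current covariance of $\{x\leftrightarrow a\}$ and $\{y\leftrightarrow a\}$. By
It\^o's formula, while an edge is revealed,
\begin{equation}\label{e:ito}
\mathrm dK=\partial K\dd W,\qquad \mathrm dS=\partial S\dd W-\mathrm d\Lambda .
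\end{equation}

\begin{lem}\label{l:KS}
At every pair $(x,y)$ and at all times,
\[
0\le K\le S\le\tau,\qquad \partial K\le0,\qquad
(\partial K)^2\le8\tau\,v(x)v(y),\qquad 0\le-\partial S\lesssim-\partial K+\eta .
\]
\end{lem}

\begin{proof}
Harris' inequality gives $K\le S$. An open path from $x$ to $y$ either avoids $\A$ or
contains disjoint paths from $x$ and $y$ to $\A$, so BK gives $S\le\tau$.

We have $-\partial K=[xyz|a]^0$. Condition on $\cl(a)$ and apply \eqref{e:gla} in the
remaining network, where $x\leftrightarrow y$ has probability at most $\tau(x,y)$.
Cauchy--Schwarz then gives the bound on $(\partial K)^2$. Finally,
\[
-\partial S=\big(v(x)u^0(y)-[zx|ay]^0\big)+\big(v(y)u^0(x)-[zy|ax]^0\big)
+2p_e\,v(x)v(y).
\]
To the first two terms apply \eqref{e:dec1} with $(a,g)$ replaced by $(z,a)$. For the
last term, BHK gives $v(x)v(y)\le[xyz|a]^0$.
\end{proof}

To \emph{explore at $o$} will mean the following. We attach a new vertex $a$ to $o$ by
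an edge of probability $1/2$, and run a complete exploration from $a$. Sums over
vertices do not include $a$. Initially $u=\tau(o,\cdot)/2$ and $K\ge\tau/2$.

\begin{prop}[Two-sided bound on the covariations]\label{p:QV}
For any exploration at $o$, with or without deletions, w.o.p.
\begin{align}
\Lambda(x,y)&\lesssim\tau(x,y)+\eta&&\text{for all }x,y,\label{e:up}\\
\Lambda(x,y)&\gtrsim\tau(x,y)&&\text{for all }x\in\A_\infty\text{ and all }y.\label{e:low}
\end{align}
The constants do not depend on the exploration rule.
\end{prop}

\begin{proof}
Fix $x,y$. The process $K$ is a martingale plus upward jumps at deletions, and it stays
in $[0,\tau]$. After any stopping time, the expected sum of these jumps is therefore at
most $\tau$. By Lemma~\ref{l:KS}, the expected sum of the jumps of $S$ is then
$\lesssim\tau+\eta$. Since $0\le S\le\tau$, \eqref{e:ito} gives
$\E_\sigma[\Lambda_\infty-\Lambda_\sigma]\lesssim\tau+\eta$. Now (M2) proves
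\eqref{e:up}.

For \eqref{e:low} we may assume $\tau>0$. If $x$ is absorbed, then $K$ reaches $0$, so
its martingale part has fallen by at least $\tau/2$. The quadratic variation of that
martingale is at most $8\tau\Lambda$. The exponential martingale inequality gives
\[
\P\big(x\in\A_\infty,\ \Lambda\le\tau/\lambda\big)\le e^{-\lambda/64}.
\]
Take $\lambda$ to be a large multiple of $\log n$.
\end{proof}

\subsection{A domination principle}\label{ss:dom}

\begin{prop}\label{p:dom}
Let $D$ be a set of vertices. Let $\mu,\nu$ be measures with $|\mu|\le n^2$ and
$T\nu\ge T\mu+1$ on $D$. Then, for every vertex $o$,
\[
T\mu(o)-T_D\mu(o)\lesssim T\nu(o)+\eta .
\]
\end{prop}

\begin{proof}
Let $\lambda>0$. Explore at $o$, revealing the current edge if $v(\mu)>\lambda v(\nu)$
and deleting it otherwise. Then $\Lambda(x,\nu)\le\Lambda(x,\mu)/\lambda$ for every $x$.
By Proposition~\ref{p:QV}, w.o.p. every absorbed vertex $x$ satisfies
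$T\nu(x)\lesssim(T\mu(x)+1)/\lambda$. We can therefore choose $\lambda\lesssim1$ so that
w.o.p. no vertex of $D$ is absorbed. Absorbed vertices are joined to $a$ by open paths
inside $\A_\infty$, so
\[
\E\mu(\A_\infty)\le\tfrac12T_D\mu(o)+\eta .
\]
On the other hand, a deletion changes $u(\mu)-\lambda u(\nu)$ by
$-p_e(v(\mu)-\lambda v(\nu))\ge0$. This process is thus a submartingale. It starts at
$\frac12(T\mu(o)-\lambda T\nu(o))$, and its final value is at most $\mu(\A_\infty)$.
\end{proof}

\section{The subcritical phase via cluster capacities}\label{s:sub}

From now on $G$ is transitive, and we omit the subscript $p$ when there is only one
parameter. In Section~\ref{ss:cap} we estimate capacities of clusters. In
Section~\ref{ss:size} we deduce a formula for $M$, and in Section~\ref{ss:comp} we
compare two parameters.

\subsection{Capacity and volume}\label{ss:cap}
For $r\ge0$ put
\[
\tau^{[r]}=\tau\one_{\{\tau\ge r\}},\qquad
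H^{[r]}=\sum_y\tau^{[r]}(o,y)^{3/2},\qquad H=H^{[0]}.
\]
Note that $1\le H^*\le H\le\chi$. For $r\le1$ and a nonempty set $D$, let
\[
\Capa_r(D)=\max_\nu\frac{|\nu|^2}{\tau^{[r]}(\nu,\nu)},
\]
where $\nu$ ranges over nonzero measures on $D$. By the first-order conditions, a
suitable multiple $e_D$ of a maximiser satisfies
\begin{equation}\label{e:eq}
|e_D|=\Capa_r(D),\qquad \tau^{[r]}(\cdot,e_D)\ge1\text{ on }D,
\text{ with equality on the support of }e_D .
\end{equation}

Apply Proposition~\ref{p:dom} with $D$ the support of $\mu$ and $\nu\equiv3/\chi$. This
yields a maximum principle: there is a number $L_1\lesssim1$ such that
\begin{equation}\label{e:max}
T\mu\le2\text{ on the support of }\mu\quad\Longrightarrow\quad
T\mu<L_1\text{ everywhere}.
\end{equation}

\begin{lem}\label{l:vol}
W.o.p., $H^{[L_1r]}\Capa_r(\cl(o))\lesssim M$ for all $r\in[0,1]$.
\end{lem}

\begin{proof}
Explore at $o$ without deletions. By Doob's inequality,
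\[
\E_\sigma\sup_{t\ge\sigma}u_t(y)\le u_\sigma(y)\big(1-\log u_\sigma(y)\big)
\lesssim u_\sigma(y)+1/n .
\]
By \eqref{e:tight} and (M3), w.o.p. $\sum_yu_t(y)\lesssim M$ at all times. Applying (M2)
to $\sum_y\sup_{s\le t}u_s(y)$ shows that $\sum_yu^*(y)\lesssim M$ w.o.p.

The edge $\{a,o\}$ is open with probability $1/2$, independently of $\cl(o)$, so we may
work on this event. Let $\nu$ be a measure on $\cl(o)$. Since
$\tau(\nu,\nu)\ge|\nu|^2/n$, Proposition~\ref{p:QV} and (M1) give
\[
T\nu(y)\lesssim\Lambda(\nu,y)\le\sqrt{\Lambda(\nu,\nu)\Lambda(y,y)}
\lesssim\sqrt{\tau(\nu,\nu)}\,\big(u^*(y)+\eta\big).
\]
Hence w.o.p., for all families $(\nu_y)$ of measures on $\cl(o)$, and with $0/0=0$,
\begin{equation}\label{e:family}
\sum_y\frac{T\nu_y(y)}{\sqrt{\tau(\nu_y,\nu_y)}}\lesssim M .
\end{equation}

Fix a level $\ell\ge L_1r$ with $0<\ell\le1$. Let $U_y=\{x:\tau(x,y)\ge\ell\}$, and let
$\nu_y$ be the restriction of $e_{\cl(o)}$ to $U_y$. By \eqref{e:eq}, any measure
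$\mu\le e_{\cl(o)}$ with $|\mu|\le L_1/\ell$ satisfies $T\mu\le1+r|\mu|\le2$ on its
support. If $|\nu_y|\ge L_1/\ell$, then the multiple $\mu$ of $\nu_y$ with mass
$L_1/\ell$ has $T\mu(y)\ge L_1$, which contradicts \eqref{e:max}. So
$|\nu_y|<L_1/\ell$, and consequently $\tau(\nu_y,\nu_y)\le2|\nu_y|$. The summand in
\eqref{e:family} is therefore at least
$\ell\sqrt{|\nu_y|/2}\gtrsim\ell^{3/2}|\nu_y|$. Summing over $y$ and using transitivity,
\[
\ell^{3/2}\,|U_o|\,\Capa_r(\cl(o))\lesssim M .
\]
If $L_1r>1$ there is nothing to prove. Otherwise, sum this bound over $\ell=1$ and over
the $O(\log n)$ levels $2^j\max\{L_1r,1/V\}\le1$. Values of $\tau$ below $1/V$
contribute at most $1$ to $H$, so they are covered by the level $\ell=1$.
\end{proof}

A bound in the opposite direction comes from \eqref{e:gla}. With Cauchy--Schwarz it
gives $\sum_z[xyz]\le3\chi\sqrt{\tau(x,y)}$. Averaging over the root, we get for every
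automorphism-invariant kernel $f\ge0$ that
\begin{equation}\label{e:energy}
\E\sum_{x,y\in\cl(o)}f(x,y)\le3\chi\sum_yf(o,y)\sqrt{\tau(o,y)} .
\end{equation}

\subsection{The size of the largest cluster}\label{ss:size}

\begin{prop}\label{p:size}
Let $s=\E|\cl(o)|^2/\chi$. Then $M\approx s\approx\chi^2/H$.
\end{prop}

\begin{proof}
By \eqref{e:tight}, $s\lesssim M$. It remains to show that
$M\lesssim\chi^2/H\lesssim s$. Explore at $o$ without deletions. Write $\one$ for the
counting measure on $G$ and $\nu$ for the counting measure on $\cl(o)$.

\emph{Lower bound on $s$.} The martingale $u(\one)$ has quadratic variation
$\Lambda(\one,\one)$, so $\E\Lambda(\one,\one)\le\chi s$. When $\{a,o\}$ is open,
Proposition~\ref{p:QV} gives w.o.p.
\[
\chi|\nu|\lesssim\Lambda(\nu,\one)\lesssim\sqrt{\tau(\nu,\nu)\Lambda(\one,\one)} .
\]
By Cauchy--Schwarz and \eqref{e:energy},
\[
\chi s\gtrsim\chi^2\,\E\frac{|\nu|^2}{\tau(\nu,\nu)}
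\ge\frac{\chi^4}{\E\tau(\nu,\nu)}\ge\frac{\chi^3}{3H}.
\]

\emph{Upper bound on $M$.} Let $F(D)=\sum_{x,y}(\tau-\tau_D)(x,y)$. Apply
Proposition~\ref{p:dom} to the measures $\one$ and $2\chi e_D$, with $r=0$, and sum over
the root. This gives $F(D)\lesssim\chi^2\Capa_0(D)$ for every nonempty $D$. By
Lemma~\ref{l:vol}, $F(\cl(o))\lesssim\chi^2M/H$ w.o.p. Conditioning on $\cl(a)$ shows
that $K_t=\E_t\tau_{\cl(a)}$. So, by Lemma~\ref{l:KS},
\[
\E_\sigma\big[(\Lambda_\infty-\Lambda_\sigma)(\one,\one)\big]
=\sum_{x,y}(S_\sigma-K_\sigma)(x,y)\le\sum_{x,y}(\tau-K_\sigma)(x,y)
\le\E_\sigma F(\cl(o)).
\]
By (M3) and (M2), $\Lambda(\one,\one)\lesssim\chi^2M/H$ w.o.p. By (M1),
$|\cl(o)|\lesssim\chi+\chi\sqrt{M/H}$ w.o.p. A union bound over $o$ gives the same bound
for $M$. Since $H\le\chi$, we conclude that $M\lesssim\chi^2/H$.
\end{proof}

\subsection{Comparison of two parameters}\label{ss:comp}

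\begin{lem}\label{l:comp}
Let $p\le q$, $r\in[0,1]$ and $U=\{y:\tau_q(o,y)\ge r\}$. Then
\[
H_q^{[L_1r]}\lesssim\frac{M_q}{M_p}\,H_q^{2/3}
\Big(\sum_{y\in U}\tau_p(o,y)^{3/2}\Big)^{1/3}.
\]
\end{lem}

\begin{proof}
Use the monotone coupling. The counting measure $\nu$ on the $p$-cluster of $o$ is
supported on the $q$-cluster of $o$. By Lemma~\ref{l:vol} at $q$, w.o.p.
$H_q^{[L_1r]}|\nu|^2\lesssim M_q\,\tau_q^{[r]}(\nu,\nu)$. Take expectations and apply
\eqref{e:energy} at $p$:
\[
H_q^{[L_1r]}\chi_ps_p\lesssim M_q\,\chi_p\sum_{y\in U}\tau_q(o,y)\sqrt{\tau_p(o,y)} .
\]
Now use $s_p\approx M_p$ and H\"older's inequality.
\end{proof}

Let $N_p=V\chi_p/M_p^2\ge1$. This is the effective number of large clusters. By
Proposition~\ref{p:size}, $M^3/(V^2H)\approx N^{-2}$. Lemma~\ref{l:comp} with $r=0$ says
that $M_p^3/H_p\lesssim M_q^3/H_q$. Therefore
\begin{equation}\label{e:Nmono}
N_q\lesssim N_p\qquad\text{and}\qquad R(q)\gtrsim N_q^{-2}\gtrsim N_p^{-2}
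\qquad(p\le q).
\end{equation}
H\"older's inequality gives $\chi^*\le V^{1/3}(H^*)^{2/3}$. Also
$V\chi=\E|\cl_1|^2+V\chi^*$. With \eqref{e:tight}, we obtain
\begin{equation}\label{e:NR}
V\chi_p^*\le M_p^2R(p)^{-2/3},\qquad 1\le N_p\lesssim1+R(p)^{-2/3}.
\end{equation}
Together, \eqref{e:Nmono} and \eqref{e:NR} prove Theorem~\ref{t:main}(a) when
$R(p)\le1$.

\begin{proof}[Proof of Theorem~\ref{t:main}(b)]
Work at $p$, and let $Z$ count the vertices in clusters of size at least $s/2$. We have
$\E[|\cl(o)|^2;|\cl(o)|\ge s/2]\ge\chi s/2$. Since $|\cl_1|\lesssim M\approx s$ w.o.p.,
it follows that $\E Z\gtrsim V\chi/M=NM$. By BK, $\Var Z\le V\chi=NM^2$. So
$Z\ge\E Z/2$ outside an event of probability $\lesssim1/N$. If in addition
$|\cl_1|\lesssim M$, then the number of clusters of size at least
$s/2\gtrsim|\cl_1|$ is $\gtrsim N$. Finally, $N_p\gtrsim R(q)^{-1/2}$ by
\eqref{e:Nmono}.
\end{proof}

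\section{The supercritical phase via a two-level exploration}\label{s:super}

In Section~\ref{ss:setup} we state the key proposition, and in Section~\ref{ss:end} we
deduce the rest of Theorem~\ref{t:main} from it. The proposition is proved in
Sections~\ref{ss:two}--\ref{ss:last}.

\subsection{Set-up}\label{ss:setup}
Fix $p\le q$. We may assume that $R(p)\ge1$: otherwise (a) is already proved, and (c) is
handled at the end of Section~\ref{ss:end}. Put
\[
\varepsilon=R(p)^{-2/9},\qquad \delta=\varepsilon^{1/4},\qquad
h=\frac1{\varepsilon M_p},\qquad \theta_p=\frac{M_p}V,\qquad\theta_q=\frac{M_q}V .
\]
All these numbers are bounded below by a fixed power of $1/V$, so errors $\eta$ will be
negligible. By \eqref{e:Nmono} and \eqref{e:NR}, $N_p\approx N_q\approx1$. With
Proposition~\ref{p:size} and \eqref{e:NR}, this gives
\begin{equation}\label{e:scales}
\chi_q\approx V\theta_q^2,\qquad H_p\approx V\theta_p^3,\qquad
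H_q\approx V\theta_q^3,\qquad h^2V\chi_p^*\le\varepsilon .
\end{equation}

Realise percolation at $q$ as the union of \emph{blue} edges, of probability $p$, and
independent \emph{red} edges. Call a $q$-cluster \emph{bad} if every blue cluster
inside it has size at most $1/h$. Let $B$ be the $q$-cluster of $o$.

\begin{prop}[Bad clusters carry little mass]\label{p:bad}
$\E[|B|;B\text{ is bad}]\lesssim\delta\,\chi_q$.
\end{prop}

Add a ghost vertex $g$ to the blue network, joined to each vertex with probability
$1-e^{-h}$. The ghost is not used in forming $q$-clusters or blue clusters. In this
network, let
\[
\vartheta=[og],\qquad S_0(x,y)=[xy]-\vartheta^2 .
\]
We claim that
\begin{equation}\label{e:ghost}
\tfrac12\theta_p\le\vartheta\le2\theta_p,\qquad
\|S_0(o,\cdot)\|_{3/2}\lesssim\varepsilon\,V^{2/3}\theta_p^2 .
\end{equation}
Indeed, $\vartheta\le\theta_p+h\chi_p^*\le2\theta_p$, and
$V\vartheta\ge\E_p[|\cl_1|(1-e^{-h|\cl_1|})]\ge M_p-1/(eh)$. Next,
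Corollary~\ref{c:GZ} gives $S_0(o,y)\lesssim[oy|g]+\eta$. By Harris' inequality and the
second bound in \eqref{e:tight},
\[
[oy|g]=\E_p\big[e^{-h|\cl(o)|};o\leftrightarrow y\big]
\le\tau_p^*(o,y)+\tau_p(o,y)\,\E_pe^{-h|\cl_1|}
\le\tau_p^*(o,y)+C\varepsilon\,\tau_p(o,y).
\]
Since $(H_p^*)^{2/3}=\varepsilon^3V^{2/3}\theta_p^2$, the claim follows from
\eqref{e:scales}.

\subsection{Proof of Theorem~\ref{t:main}(a) and (c) subject to
Proposition~\ref{p:bad}}\label{ss:end}

\emph{Uniqueness.} Let $B_1$ be the $q$-cluster containing the largest blue cluster.
Any other $q$-cluster is either bad, or contains another blue cluster of size greater
than $1/h$. The expected number of such blue clusters is at most
$h^2V\chi_p^*\le\varepsilon$, and w.o.p. all $q$-clusters have size $\lesssim M_q$.
Summing over $q$-clusters $B'$, we obtain
\begin{equation}\label{e:uniq}
V\chi_q^*\le\E\sum_{B'\ne B_1}|B'|^2\lesssim\delta V\chi_q+\varepsilon M_q^2
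\lesssim\delta M_q^2 .
\end{equation}

\emph{Concentration.} For this step only, attach a ghost of intensity
$h'=(1+V\chi_q^*)^{-1/2}$ to percolation at $q$. Let $Z$ be the number of vertices
connected to it. Then
\[
\E\big|Z-|\cl_1|\big|\le\E_q\big[|\cl_1|e^{-h'|\cl_1|}\big]+h'V\chi_q^*\le2/h' ,
\]
and by Corollary~\ref{c:GZ},
\[
\Var Z\lesssim1+\E_q\sum_i|\cl_i|^2e^{-h'|\cl_i|}\le2/(h')^2 .
\]
So $\E_q\big||\cl_1|-M_q\big|\lesssim1/h'\lesssim\delta^{1/2}M_q$, where we used
\eqref{e:uniq} and $M_q\ge V^{2/3}$. By \eqref{e:tight},
$\Var_q|\cl_1|\lesssim\delta^{1/2}M_q^2$.

If the largest $q$-cluster is not $B_1$, then either its size is below $M_q/2$, or the
sum in \eqref{e:uniq} is at least $M_q^2/4$. Both events have probability
$\lesssim\delta^{1/2}$. Since $\delta^{1/2}=R(p)^{-1/36}$, this proves (c) for
$R(p)\ge1$.

\emph{Irreversibility.} Let $r=\theta_q^2/\delta$ and $U=\{y:\tau_q(o,y)\ge r\}$. Then
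$|U|\le H_qr^{-3/2}\lesssim\delta^{3/2}V$. Since $\tau_p\le\vartheta^2+S_0$,
\eqref{e:ghost} gives
$\sum_{y\in U}\tau_p(o,y)^{3/2}\lesssim\delta^{3/2}V\theta_p^3$. By Lemma~\ref{l:comp},
$H_q^{[L_1r]}\lesssim\delta^{1/2}V\theta_q^3$, and this is trivial if $r>1$. Using
\eqref{e:uniq} and $1\le V\theta_q^3/R(p)$, we find
\[
H_q^*\le1+H_q^{[L_1r]}+\sqrt{L_1r}\,\chi_q^*\lesssim\delta^{1/2}V\theta_q^3 .
\]
This says that $R(q)\gtrsim R(p)^{1/36}$, and completes the proof of (a).

\emph{The range of part (c).} Part (c) is a statement about the supercritical side and
is to be read with $R(p)\ge1$. For $R(p)<1$ its probability bound is trivial, and
\eqref{e:Nmono} and \eqref{e:NR} give the moment bound with the exponent $2/3$ in place
of $1/36$. \qed

\subsection{The two-level exploration}\label{ss:two}
We explore $B$ in rounds. Set $z_1=o$. In round $i$, reveal the blue cluster
$\mathcal C_i$ of $z_i$ as in Definition~\ref{d:expl}. Then reveal red edges leaving
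$\mathcal C_1\cup\dots\cup\mathcal C_i$, in the same continuous way, until an open one is
found. Call its outer endpoint $z_{i+1}$. If there is none, stop. Ghost edges are never
revealed, and no edge is deleted.

Let $G_i$ be the blue network with ghost, with $\mathcal C_1,\dots,\mathcal C_{i-1}$
removed. Let $\vartheta_i(x)$ be the probability of $x\leftrightarrow g$ in $G_i$, and
set it to zero if $x$ has been removed. For $x\in B$, it decreases from $\vartheta$ to
$0$ during the exploration. Define
\[
\mathcal Y(x)=\sum_i\big(\vartheta_i(x)-\vartheta_{i+1}(x)\big)e^{-h|\mathcal C_i|}\ge0 .
\]
If $B$ is bad and $x\in B$, then $\mathcal Y(x)\ge\vartheta/e$. So
Proposition~\ref{p:bad} will follow from
\begin{equation}\label{e:goal}
\E\sum_{x\in B}\mathcal Y(x)\lesssim\delta\,\theta_p\chi_q .
\end{equation}

During round $i$, put $a=z_i$ and consider, in $G_i$, the martingales
\[
X=[ag],\qquad Y(x)=\vartheta_i(x)[a|g]-[xg|a].
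\]
At the end of the round, $X=1-e^{-h|\mathcal C_i|}$, and $Y(x)$ equals the $i$th term of
$\mathcal Y(x)$. At the start, $Y(x)$ equals the covariance $c_i(x)$ of
$\{x\leftrightarrow g\}$ and $\{z_i\leftrightarrow g\}$ in $G_i$. Hence
\begin{equation}\label{e:split}
\mathcal Y(x)=\sum_ic_i(x)+\int\partial Y(x)\dd W .
\end{equation}
Here and below, derivatives of blue quantities vanish while a red edge is revealed.

\subsection{Two quadratic estimates}
Let $\mathcal H=\E\sum_i(1-e^{-h|\mathcal C_i|})^2$. A given blue cluster lies in $B$
for as many choices of the root as there are vertices in its $q$-cluster. Averaging over
the root and using \eqref{e:tight} and \eqref{e:scales}, we get
\begin{equation}\label{e:haz}
\E\int(\partial X)^2\dd t\le\mathcal H
\lesssim\frac{M_q}V\big(1+h^2V\chi_p^*\big)\lesssim\theta_q .
\end{equation}

For the second estimate, identify $g$ and all vertices found so far into a single source
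in the blue network. Let $v,K,S,\Lambda$ be the quantities of Section~\ref{s:mart} for
this source. Before $z_1$ is added we have $K\le S=S_0$. Adding $z_i$ amounts to raising
the probability of an extra boundary edge from $0$ to $1$. By Lemma~\ref{l:KS} this does
not increase $S$. It decreases $K(x,y)$ by
\[
\Gamma_i(x,y)=[xyz_i|g],\quad\text{computed in }G_i .
\]
Let $J_t=\P_t(x,y\in B)$. The event is increasing, so $\partial J\ge0$, whereas
$\partial S\le0$ and $\partial K\le0$. By \eqref{e:ito} and the product rule, both
\[
JS(x,y)+\int J\dd\Lambda(x,y)\qquad\text{and}\qquad
JK(x,y)+\sum_iJ_{t_i}\Gamma_i(x,y)
\]
are supermartingales. Here $t_i$ is the starting time of round $i$, and the sum runs
over the rounds begun so far. Consequently,
\begin{equation}\label{e:en}
\max\Big\{\E\sum_{x,y\in B}\Lambda(x,y),\ \E\sum_{x,y\in B}\sum_i\Gamma_i(x,y)\Big\}
\le\mathcal E:=\E\sum_{x,y\in B}S_0(x,y).
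\end{equation}
By \eqref{e:energy} at $q$, H\"older's inequality, \eqref{e:scales} and
\eqref{e:ghost},
\[
\mathcal E\le3\chi_qH_q^{1/3}\|S_0(o,\cdot)\|_{3/2}
\lesssim\varepsilon\,\chi_qV\theta_q\theta_p^2 .
\]
Together with \eqref{e:haz}, this gives
\begin{equation}\label{e:EH}
\sqrt{\mathcal E\mathcal H}\lesssim\varepsilon^{1/2}\theta_p\chi_q .
\end{equation}

\subsection{Proof of Proposition~\ref{p:bad}}\label{ss:last}
We bound the contributions of the two terms in \eqref{e:split} to \eqref{e:goal}.

\medskip\noindent\textbf{The initial values.}
Inequality \eqref{e:dec2} is deterministic and holds for all measures. We may therefore
apply it in $G_i$ to the counting measure on the part of $B$ that lies in $G_i$:
\[
\sum_{x\in B}c_i(x)\lesssim
\Big(\E_{t_i}\big[(1-e^{-h|\mathcal C_i|})^2\big]
\sum_{x,y\in B}\Gamma_i(x,y)\Big)^{1/2}+\eta .
\]
Sum over $i$ and take expectations. By Cauchy--Schwarz, \eqref{e:en} and \eqref{e:EH},
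\begin{equation}\label{e:first}
\E\sum_{x\in B}\sum_ic_i(x)\lesssim\varepsilon^{1/2}\theta_p\chi_q .
\end{equation}

\medskip\noindent\textbf{The stochastic integral.}
In round $i$,
\[
\partial X=[zg|a]^0,\qquad \partial Y(x)=[xzg|a]^0-\vartheta_i(x)[zg|a]^0 .
\]
With the current edge closed, condition on the cluster of $a$ in $G_i$, on the event
$a\not\leftrightarrow g$. Let primes denote probabilities in the remaining network; they
are zero if they involve a removed vertex. Since $[xg]'\le\vartheta_i(x)\le\vartheta$,
Corollary~\ref{c:GZ} gives
\[
\partial Y(x)\le\E^0\big[[xzg]'-[xg]'[zg]';\,a\not\leftrightarrow g\big]
\lesssim\E^0\Big[\sqrt{\vartheta\,[zg]'\,([xz|g]'+\eta)};\,a\not\leftrightarrow g\Big].
\]
On this event, $[zg]'$ integrates to $\partial X$, and $[xz|g]'$ integrates to
$[xz|a|g]^0\le v(x)$. By Cauchy--Schwarz, the positive part of $\partial Y(x)$ satisfies
\[
(\partial Y(x))_+^2\lesssim\vartheta\,\partial X\,\big(v(x)+\eta\big).
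\]
Apply Cauchy--Schwarz once more, with \eqref{e:haz}, \eqref{e:en} and \eqref{e:EH}:
\begin{equation}\label{e:pos}
\E\sum_{x\in B}\int(\partial Y(x))_+^2\dd t
\lesssim\vartheta\sqrt{\mathcal E\mathcal H}+\eta
\lesssim\varepsilon^{1/2}\theta_p^2\chi_q .
\end{equation}

Only the positive part is needed, because $\{x\in B\}$ is an increasing event. Indeed,
let $I_t(x)=\P_t(x\in B)$, so that $\partial I(x)\ge0$. It\^o's formula for $I\log I$
gives
\begin{equation}\label{e:ent}
\sum_x\E\int\frac{(\partial I(x))^2}{I(x)}\dd t
\le-2\sum_x\tau_q(o,x)\log\tau_q(o,x)\lesssim\chi_q .
\end{equation}
By the It\^o isometry and Cauchy--Schwarz,
\begin{align*}
\E\sum_{x\in B}\int\partial Y(x)\dd W
&=\sum_x\E\int\partial Y(x)\,\partial I(x)\dd t\\
&\le\Big(\sum_x\E\int I(x)(\partial Y(x))_+^2\dd t\Big)^{1/2}
\Big(\sum_x\E\int\frac{(\partial I(x))^2}{I(x)}\dd t\Big)^{1/2}.
\end{align*}
The first sum on the last line equals the left side of \eqref{e:pos}. By \eqref{e:pos}
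and \eqref{e:ent}, the whole expression is
$\lesssim\varepsilon^{1/4}\theta_p\chi_q$. Together with \eqref{e:split} and
\eqref{e:first}, this proves \eqref{e:goal}, and hence Proposition~\ref{p:bad}. \qed

\medskip\noindent\textbf{Note on the statement.} As recorded in Section~\ref{ss:end}, the
moment bound in Theorem~\ref{t:main}(c) is asserted under the hypothesis $R(p)\ge1$.
This is the only case used in Corollary~\ref{c:window}.

\begin{thebibliography}{99}\small

\bibitem{BHK} J. van den Berg, O. H\"aggstr\"om and J. Kahn. Some conditional
correlation inequalities for percolation and related processes. \emph{Random Structures
Algorithms} 29 (2006).

\bibitem{BBN} A. Blanc-Renaudie, N. Broutin and A. Nachmias. The scaling limit of
critical hypercube percolation. arXiv:2401.16365.

\bibitem{Bol} B. Bollob\'as. The evolution of random graphs. \emph{Trans. Amer. Math.
Soc.} 286 (1984).

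\bibitem{BCHSS} C. Borgs, J. Chayes, R. van der Hofstad, G. Slade and J. Spencer. Random
subgraphs of finite graphs: I. The scaling window under the triangle condition.
\emph{Random Structures Algorithms} 27 (2005).

\bibitem{BCKS} C. Borgs, J. Chayes, H. Kesten and J. Spencer. The birth of the infinite
cluster: finite-size scaling in percolation. \emph{Comm. Math. Phys.} 224 (2001).

\bibitem{DW} J. Ding and M. Wirth. Percolation for level-sets of Gaussian free fields on
metric graphs. \emph{Ann. Probab.} 48 (2020).

\bibitem{DPR} A. Drewitz, A. Pr\'evost and P.-F. Rodriguez. Cluster capacity functionals
and isomorphism theorems for Gaussian free fields. \emph{Probab. Theory Related Fields}
183 (2022).

\bibitem{Easo} P. Easo. Existence of a percolation threshold on finite transitive
graphs. \emph{Int. Math. Res. Not.} (2023).

\bibitem{EH} P. Easo and T. Hutchcroft. Supercritical percolation on finite transitive
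graphs I: Uniqueness of the giant component. arXiv:2112.12778.

\bibitem{EG} R. Eldan and R. Gross. Concentration on the Boolean hypercube via pathwise
stochastic analysis. \emph{Invent. Math.} 230 (2022).

\bibitem{ER} P. Erd\H{o}s and A. R\'enyi. On the evolution of random graphs. \emph{Publ.
Math. Inst. Hungar. Acad. Sci.} 5 (1960).

\bibitem{FHHH} L. Federico, R. van der Hofstad, F. den Hollander and T. Hulshof.
Expansion of percolation critical points for Hamming graphs. arXiv:1701.02099.

\bibitem{Gla} N. Gladkov. Percolation inequalities and decision trees. arXiv:2408.08457.

\bibitem{GZ} N. Gladkov and A. Zimin. Bond percolation does not simulate site
percolation. arXiv:2404.08873.

\bibitem{Gri} G. Grimmett. \emph{Percolation}. Second edition, Springer, 1999.

\bibitem{HP} O. H\"aggstr\"om and Y. Peres. Monotonicity of uniqueness for percolation
on Cayley graphs: all infinite clusters are born simultaneously. \emph{Probab. Theory
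Related Fields} 113 (1999).

\bibitem{HN} R. van der Hofstad and A. Nachmias. Hypercube percolation. \emph{J. Eur.
Math. Soc.} 19 (2017).

\bibitem{Hut} T. Hutchcroft. Power-law bounds for critical long-range percolation below
the upper-critical dimension. \emph{Probab. Theory Related Fields} 181 (2021).
arXiv:2008.11197.

\bibitem{JW} S. Janson and L. Warnke. On the critical probability in percolation.
arXiv:1611.08549.

\bibitem{NP} A. Nachmias and Y. Peres. Critical random graphs: diameter and mixing time.
\emph{Ann. Probab.} 36 (2008).

\bibitem{OAI} OpenAI. No percolation at criticality on quasi-transitive graphs.
Preprint, 2026, github.com/openai/math.

\bibitem{QM} Quasi-multiplicativity and scaling relations in three-dimensional critical
percolation. Preprint, arXiv:2612.50439.

\bibitem{Sch} R. Schonmann. Stability of infinite clusters in supercritical percolation.
\emph{Probab. Theory Related Fields} 113 (1999).

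\end{thebibliography}
\end{document}
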